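\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}

\title[Undistorted hyperbolic Kazhdan groups]{Hyperbolic Kazhdan groups and QI-embeddings into non-Archimedean linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
For every odd prime $p$ we construct an infinite hyperbolic group with Kazhdan's property (T) which is a quasi-isometrically embedded subgroup of some $\SL_n(\F_p((1/t)))$. All of its complex representations have bounded image. We also obtain a discrete, undistorted, Zariski-dense Kazhdan subgroup of infinite covolume in an almost simple group over a local field of characteristic $p$. The examples are groups of units in the group algebra of a hyperbolic triangle group.
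\end{abstract}

\maketitle

\section{Introduction}

Which non-positively curved groups can be realised as undistorted groups of matrices over a local field? Llosa Isenrich and Tsouvalas \cite{LT24} showed that linearity is not enough, even for subgroups of ${\rm CAT}(0)$ groups with strong finiteness properties. In the positive direction, much is known over $\mathbb{R}$: uniform lattices are undistorted, and so are suitable representations of all cubulated hyperbolic groups \cite{DFWZ23}. Over non-Archimedean fields the supply of examples is much smaller. Apart from lattices, the discrete groups discussed in \cite{Tso26} are essentially free products, and the existence of a discrete hyperbolic subgroup which is not virtually free is recorded there as an open problem.

Groups with Kazhdan's property (T) are a natural test case. They fix a point in every action on a tree or a ${\rm CAT}(0)$ cube complex \cite{NR97}, so they cannot be assembled by amalgamation or cubulation. Infinite Kazhdan lattices over non-Archimedean fields have higher rank and are never hyperbolic. The purpose of this work is to show that hyperbolic Kazhdan groups nevertheless occur as undistorted subgroups over such fields.

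\begin{theorem}\label{thm:main}
For every odd prime $p$ there is an infinite torsion-free hyperbolic group $\Gamma$ with the following properties:
\begin{enumerate}
\item $\Gamma$ has property {\rm (T)} and is the fundamental group of a finite, two-dimensional, locally ${\rm CAT}(-1)$ complex;
\item for some $n$ there is a faithful representation $\Gamma\to\SL_n(\F_p[t])$ which is a quasi-isometric embedding into $\SL_n(\F_p((1/t)))$; and
\item every representation $\Gamma\to\GL_d(\mathbb{C})$ has relatively compact image.
\end{enumerate}
\end{theorem}

By (2), $\Gamma$ embeds quasi-isometrically in $\SL_n(k)$ for every local field $k$ of characteristic $p$. By (3), it has no discrete faithful representation over $\mathbb{R}$ or $\mathbb{C}$. This is the reverse of the behaviour of the classical hyperbolic Kazhdan groups, the uniform lattices in $\mathsf{Sp}(n,1)$, $n\geq 2$, and $\mathsf{F}_4^{-20}$, whose non-Archimedean representations are bounded \cite{GS92}. Two-dimensional hyperbolic Kazhdan groups are plentiful \cite{Zuk96,BS97,LMW19,CCKW22}, and ours belong to the same class of triangles of finite groups as those in \cite{LMW19,CCKW22}. The new point is (2). We know of no earlier infinite hyperbolic Kazhdan group that is discrete in a linear group over a non-Archimedean local field.

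The embedding can also be made Zariski-dense in an almost simple group.

\begin{theorem}\label{thm:dense}
For every odd prime $p$ there are a local field $k$ of characteristic $p$, a connected absolutely almost simple $k$-group $\mathbf{H}<\SL_n$ and a subgroup $\Gamma_0<\mathbf{H}(k)$ such that:
\begin{enumerate}
\item $\Gamma_0$ is hyperbolic and has property {\rm (T)};
\item $\Gamma_0$ is discrete, quasi-isometrically embedded and Zariski-dense in $\mathbf{H}$; and
\item $\Gamma_0$ has infinite covolume in $\mathbf{H}(k)$.
\end{enumerate}
\end{theorem}

Non-arithmetic discrete groups with strong rigidity properties were found by Bass and Lubotzky \cite{BL00} as fibre products, inside products of real Lie groups. The Zariski-dense non-lattices constructed in \cite{Tso26} are free products and so do not have property (T).

Both theorems come from one explicit family of groups. Put $m=32$ and
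\[
W=\big\langle a,b,c \mid a^2,\ b^2,\ c^2,\ (ab)^2,\ (ac)^m,\ (bc)^m\big\rangle .
\]
Fix an odd prime $p$ and $\iota\in\F_{p^2}\smallsetminus\F_p$ with $\iota^2\in\F_p$. Let $q$ be an odd power of $p$, so that $\F_{q^2}=\F_q(\iota)$. For $s\in\{a,b,c\}$ the subring $\F_q+\F_q\,\iota s$ of the group algebra $\F_{q^2}[W]$ is a field. Let $U_s$ be its multiplicative group. The groups $P_1=\langle U_a,U_c\rangle$ and $P_2=\langle U_b,U_c\rangle$ are finite, and we define
\[
\Lambda_q=\big(P_1\ast_{U_c}P_2\big)\big/\big\langle\!\big\langle\,[U_a,U_b]\,\big\rangle\!\big\rangle .
\]
There is a natural homomorphism $\Lambda_q\to\F_{q^2}[W]^\times$. Hence every representation of $W$ over a field containing $\F_{q^2}$ induces a representation of $\Lambda_q$.

\begin{theorem}\label{thm:units}
Let $q$ be an odd power of $p$.
\begin{enumerate}
\item $\Lambda_q$ is infinite and acts properly and cocompactly on a two-dimensional ${\rm CAT}(-1)$ complex. It has property {\rm (T)} if $q$ is large enough.
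\item There are a finite field $\F\supset\F_{q^2}$ and a representation $\rho:W\to\GL_n(\F[t])$ such that the induced representation $\Lambda_q\to\GL_n(\F((1/t)))$ is a faithful quasi-isometric embedding.
\end{enumerate}
\end{theorem}

The group $W$ is virtually a surface group, so its representations are flexible, and $\Lambda_q$ inherits all of them. To prove (2) we construct a metric $\Theta$ on a $W$-invariant tiling of the hyperbolic plane, and a matrix coefficient of $W$ whose degree in $t$ is given by $\Theta$. An element of $\Lambda_q$ is a linear combination of many elements of $W$, and we must show that the terms of top degree do not cancel. The metric is designed so that their sum is an entry of a product of $2\times2$ matrices. These matrices are invertible because the norm form of $\F_{q^2}/\F_q$ is anisotropic.

Several ingredients have precedents. Amalgams generated by anisotropic tori go back to Phan \cite{Pha77}, and the coset graphs of $P_1$ and $P_2$ are close relatives of Morgenstern's graphs \cite{Mor94}. We bound their spectra by the multiplicity argument of Sarnak--Xue \cite{SX91} and Gowers \cite{Gow08}. The representation $\rho$ combines the Magnus embedding of right-angled Artin groups \cite{DK92}, the special covers of Haglund--Wise \cite{HW08} and Cannon's cone types \cite{Can84}. Reading off the length of a normal form from a degree is the strategy of Krammer \cite{Kra02}.

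\subsection*{Structure}
Section~\ref{sec:background} recalls the facts we need on quasi-isometric embeddings, triangles of groups and the geometry of $W$. In Section~\ref{sec:units} we prove Theorem~\ref{thm:units}(1). Section~\ref{sec:coefficients} constructs the metric $\Theta$ and the representation $\rho$. In Section~\ref{sec:proofs} we prove Theorem~\ref{thm:units}(2), deduce Theorems~\ref{thm:main} and~\ref{thm:dense}, and close with some remarks.

\section{Background and preliminary results}\label{sec:background}

\subsection{Quasi-isometric embeddings}
Let $\F$ be a finite field and $K=\F((1/t))$. We extend the degree of polynomials to $K$ and to its finite extensions. The degree of a matrix is the largest degree of an entry, so $\deg(gg')\leq\deg g+\deg g'$.

As in \cite{LT24}, a representation $\rho$ of a finitely generated group is a \emph{quasi-isometric embedding} if the norm of the Cartan projection of $\rho(g)$ is bounded above and below by increasing affine functions of the word length $|g|$. The upper bound always holds. Up to a positive factor, $\deg\rho(g)$ is the first coordinate of the Cartan projection. It therefore suffices to find $\kappa,C>0$ with $\deg\rho(g)\geq\kappa|g|-C$ for all $g$. Such a representation has finite kernel and discrete image.

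\subsection{Triangles of groups}
Let $P$ be a finite group generated by subgroups $U$ and $U'$. Its \emph{coset graph} has vertex set $P/U\sqcup P/U'$ and edge set $P/(U\cap U')$. Let $e_U\in\mathbb{C}[P]$ be the average of the elements of $U$. Let $\varepsilon(U,U')$ be the maximum of $\|\pi(e_U)\pi(e_{U'})\|$ over the non-trivial irreducible unitary representations $\pi$ of $P$. The smallest positive eigenvalue of the normalised Laplacian of the coset graph is $1-\varepsilon(U,U')$, see \cite[Section 2.3]{CCKW22}.

\begin{theorem}\label{thm:triangle}
Consider a triangle of finite groups with face group $Z$ and edge groups $U_a,U_b,U_c\neq Z$, in which each vertex group is generated by two edge groups intersecting in $Z$. Suppose that the three coset graphs have girths at least $2m_1,2m_2,2m_3$, where $\sum 1/m_i<1$. Let $\Lambda$ be the colimit.
\begin{enumerate}
\item The vertex groups embed in $\Lambda$, and $\Lambda$ is infinite. It acts on a two-dimensional ${\rm CAT}(-1)$ simplicial complex with a triangle as strict fundamental domain, with the given groups as stabilisers and with the coset graphs as links.
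\item Suppose that $\varepsilon(U_s,U_{s'})<\frac12$ for all $s\neq s'$. Then every finite index subgroup of $\Lambda$ has property {\rm (T)} and has a fixed point in every isometric action on a Hadamard manifold.
\end{enumerate}
\end{theorem}

Part (1) is the Gersten--Stallings theorem, see \cite[II.12.28]{BH99}. In (2) all links have spectral gap greater than $\frac12$. Property (T) then follows from \cite{Zuk96,BS97}, and the fixed point property from \cite{Wan98,IN05}.

\subsection{The square complex of $W$}\label{sec:square}
Let $\ell$ be the Coxeter length on $W$, let $\sgn w=(-1)^{\ell(w)}$ and let $W^+=\ker(\sgn)$. Put $W_1=\langle a,c\rangle$ and $W_2=\langle b,c\rangle$. We use the deletion condition, the subword and chain descriptions of the Bruhat order $\leq$, and Tits' solution of the word problem; see \cite{BB05}. The last of these says that a word is reduced unless braid moves produce two equal adjacent letters, and that all reduced words for an element are related by braid moves.

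The group $W$ preserves the regular tiling $X$ of the hyperbolic plane by squares, with $m$ squares around each vertex. Its vertices are the cosets $wW_1$ and $wW_2$, and its edges are the cosets $w\langle c\rangle$. We write $o_1=o$, $o_2$ and $e_0$ for the two vertices and the edge given by $w=1$. The complex $X$ is a ${\rm CAT}(0)$ square complex. The link of a vertex $v$ is an $m$-cycle whose vertices are the edges of $X$ at $v$. Every simplex of the link is stabilised by exactly one reflection fixing $v$.

Let $d$ be the graph metric on the vertices of $X$, and let $[x,y]$ be the set of vertices on geodesics from $x$ to $y$. Regarding vertices as cosets, put
\[
\ell(x,y)=\min\{\ell(w^{-1}w'):w\in x,\ w'\in y\}.
\]
The groups $W_j$ have diameter $m$, and $X$ is hyperbolic and quasi-isometric to $W$. Hence there is $C_0\geq 0$ such that
\begin{equation}\label{eq:ell}
\ell(x,v)+\ell(v,y)-C_0\leq\ell(x,y)\leq\ell(x,v)+\ell(v,y)+m\qquad\text{for }v\in[x,y].
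\end{equation}

For $x\neq v$ let $S(v,x)$ be the set of first edges of geodesics from $v$ to $x$. Any two of these edges span a square, so $S(v,x)$ is a simplex of the link of $v$. For $x,y\neq v$ let $\angle_v(x,y)$ be the distance in the link between $S(v,x)$ and $S(v,y)$.

\begin{lemma}\label{lem:square}
\textup{(i)} Let $x,y\neq v$. Then $v\in[x,y]$ if and only if $\angle_v(x,y)\geq1$. If $\angle_v(x,y)\geq2$, then every geodesic from $x$ to $y$ passes through $v$.

\noindent\textup{(ii)} Let $w\in W$ and $r=d(o_i,wo_j)$. Then $w=u_0\cdots u_r$ with $\ell(w)=\sum\ell(u_l)$ and $u_l\in W_{j_l}$, where $j_0=i,\,j_1,\dots,j_r=j$ alternate. The vertices $u_0\cdots u_{l-1}o_{j_l}$ form a geodesic from $o_i$ to $wo_j$. If $r\geq 1$ and $w$ is the shortest element of $W_iw$, then $e_0\in S(o_i,wo_j)$.
\end{lemma}

\begin{proof}
(i) The median of $x,v,y$ differs from $v$ exactly when $S(v,x)$ and $S(v,y)$ share an edge. This gives the first claim.

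Now let $v\neq v'$ be vertices of $[x,y]$ at the same distance from $x$. A hyperplane separating $v$ from $v'$ separates either $\{x,v'\}$ from $\{v,y\}$, or $\{x,v\}$ from $\{v',y\}$. Both kinds occur, and hyperplanes of different kinds cross. An edge from $v$ towards the median of $x,v,v'$ lies in $S(v,x)$ and is dual to a hyperplane of the first kind. An edge from $v$ towards the median of $y,v,v'$ lies in $S(v,y)$ and is dual to one of the second kind. These two edges span a square, so $\angle_v(x,y)\leq1$.

(ii) A geodesic gives a factorisation of this form, except that the lengths need not add. By the deletion condition we can replace the factors by subwords so that they do. The resulting path has length $r$ and is therefore a geodesic. In the last assertion $u_0=1$, so its first edge is $e_0$.
\end{proof}

\section{Kazhdan groups of units}\label{sec:units}

For $h\in\F_{q^2}[W]$ we write $h(w)$ for the coefficient of $w$. The elements satisfying
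\begin{equation}\label{eq:real}
h(w)\in\iota^{\ell(w)}\F_q\qquad\text{for all }w\in W
\end{equation}
form a subring which contains $U_a$, $U_b$ and $U_c$. Put $h^*=\sum\overline{h(w)}\,w^{-1}$, where the bar is the conjugation of $\F_{q^2}/\F_q$. This is an anti-involution. Let $Z=\F_q^\times$. We have $hh^*\in Z$ for $h\in U_s$, and hence for $h\in P_1\cup P_2$.

The group $\Lambda=\Lambda_q$ is the colimit of the triangle of groups with face group $Z$, edge groups $U_a,U_b,U_c$ and vertex groups $P_1$, $P_2$ and $P_0=U_aU_b$. The subgroup $Z$ is central. We call an element of $U_s\smallsetminus Z$ a \emph{letter of type $s$}.

\begin{lemma}\label{lem:letters}
\textup{(i)} Let $\pi$ be a product of letters whose types form a reduced word for $w$. Then $\pi(w)\neq0$, and $\supp\pi\subset\{w':w'\leq w\}$.

\noindent\textup{(ii)} Let $h\in P_j$, $j\in\{1,2\}$, be supported on elements of length at most $r<m/2$. Then $h$ is an element of $Z$ times a product of at most $r$ letters.
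\end{lemma}

\begin{proof}
Part (i) follows by expanding the product. We prove (ii) by induction on $r$, the case $r=0$ being clear.

Let $w$ and $\tilde w$ be the two elements of $W_j$ of length $r$. The element $w\tilde w^{-1}$ has length $2r<m$, and its coefficient in $hh^*\in Z$ is $h(w)\overline{h(\tilde w)}$. We may therefore assume that $h(\tilde w)=0$ and $h(w)\neq0$. Write $w=w's$ with $\ell(w')=r-1$. By \eqref{eq:real},
\[
h(w')w'+h(w)w=\iota^{r-1}w'u
\]
for a letter $u$ of type $s$. If $r\geq2$, the other element of length $r-1$ ends with $s$. Hence $hu^{-1}$ is supported on elements of length at most $r-1$.
\end{proof}

\begin{proposition}\label{prop:gap}
We have $\varepsilon(U_a,U_c)=\varepsilon(U_b,U_c)\to0$ as $q\to\infty$ through the odd powers of $p$.
\end{proposition}

\begin{proof}
The equality holds by symmetry. Throughout, $C$ denotes constants that do not depend on $q$.

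The $\F_p$-span of the elements $\iota^{\ell(w)}w$, $w\in W_1$, is an algebra. Its unit group is an algebraic group over $\F_p$. It contains two-dimensional tori $\mathbf{T}_a,\mathbf{T}_c$ with $\mathbf{T}_s(\F_q)=U_s$. By \cite[Proposition 2.2]{Bor91} these generate a connected $\F_p$-subgroup $\mathbf{G}$, and for some $r$ the product map
\[
\varphi:(\mathbf{T}_a\times\mathbf{T}_c)^r\to\mathbf{G}
\]
is surjective. The group $\mathbf{G}$ spans $\overline{\F}_p[W_1]$, which is a product of matrix algebras of size at most two because $p\nmid 2m$. So $\mathbf{G}$ is reductive and its simple factors have rank one.

Let $\nu=(e_{U_a}e_{U_c})^r$, regarded as a probability measure on $P_1$. Over a dense open subset of $\mathbf{G}$ the fibres of $\varphi$ have dimension $4r-\dim\mathbf{G}$, and hence at most $Cq^{4r-\dim\mathbf{G}}$ rational points. The preimage of the complement has at most $Cq^{4r-1}$ rational points. Thus $\nu=\nu'+\nu''$, where $0\leq\nu'\leq Cq^{-\dim\mathbf{G}}$ pointwise and $\nu''\geq0$ has mass at most $C/q$. Since $|\mathbf{G}(\F_q)|\leq Cq^{\dim\mathbf{G}}$, the index of $P_1$ in $\mathbf{G}(\F_q)$ is at most $C$ for large $q$.

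Let $G^+\unlhd\mathbf{G}(\F_q)$ be the image of the group of $\F_q$-points of the simply connected cover of $[\mathbf{G},\mathbf{G}]$. The quotient by $G^+$ is abelian \cite[2.0.2]{Del79}, and $G^+$ is a quotient of a product of groups $\SL_2(\F_{q^e})$. By Frobenius' bound, every non-trivial complex representation of $G^+$ has dimension at least $(q-1)/2$. Applied to the permutation representation on $G^+/(G^+\cap P_1)$, this shows that $G^+<P_1$ for large $q$.

Let $\pi$ be a non-trivial irreducible representation of $P_1$. If $\dim\pi=1$, then $\pi$ is non-trivial on $U_a$ or on $U_c$, so $\pi(e_{U_a})\pi(e_{U_c})=0$. Otherwise $\pi$ is non-trivial on $G^+$, and the Plancherel formula gives
\[
\tfrac{q-1}{2}\,\|\pi(\nu')\|^2\leq|P_1|\sum_g\nu'(g)^2\leq C .
\]
Therefore $\|\pi(e_{U_a})\pi(e_{U_c})\|^{2r-1}=\|\pi(\nu)\|\leq Cq^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}(1)]
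The coset graph of $P_0$ is complete bipartite, so it has girth $4$ and $\varepsilon(U_a,U_b)=0$. A cycle in the coset graph of $P_1$ or $P_2$ gives an alternating product of letters, of the same length, which lies in $Z$. By Lemma~\ref{lem:letters}(i) this length exceeds $m$. Now apply Theorem~\ref{thm:triangle} and Proposition~\ref{prop:gap}.
\end{proof}

\section{Pivots and matrix coefficients of $W$}\label{sec:coefficients}

This section concerns only $W$ and $X$. We first define a metric which detects where geodesics make a wide turn. We then realise it as the degree of a matrix coefficient.

\subsection{The metric $\Theta$}
A vertex $v\neq x,y$ is a \emph{pivot} of $(x,y)$ if $\angle_v(x,y)\geq3$. By Lemma~\ref{lem:square}(i), every geodesic from $x$ to $y$ passes through all the pivots. We call $S(v,x)$ and $S(v,y)$ the \emph{directions} at the pivot $v$.

\begin{lemma}\label{lem:pivots}
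Let $v\in[x,y]\smallsetminus\{x,y\}$.
\begin{enumerate}
\item Every pivot of $(x,y)$ other than $v$ is a pivot of $(x,v)$ or of $(v,y)$.
\item Every pivot of $(x,v)$, except possibly the one nearest to $v$, is a pivot of $(x,y)$ with the same directions. There is no exception if $v$ is a pivot of $(x,y)$. The same holds for $(v,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in[x,v]\smallsetminus\{x,v\}$ we have $S(u,v)\subset S(u,y)$. Since $S(u,y)$ is a simplex,
\[
\angle_u(x,v)-1\leq\angle_u(x,y)\leq\angle_u(x,v).
\]
This proves (1). It also shows that the last pivot $u$ of $(x,v)$ lies on every geodesic from $x$ to $y$. Hence $S(u',y)=S(u',u)=S(u',v)$ for every earlier pivot $u'$. If $v$ is a pivot of $(x,y)$, the same argument applies with $v$ in place of $u$.
\end{proof}

For $x\neq y$ let $v_1,\dots,v_r$ be the pivots of $(x,y)$ in order, and put $v_0=x$ and $v_{r+1}=y$. Define
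\[
\psi(x,y)=\sum_{i=0}^r\big(\ell(v_i,v_{i+1})+m+1\big),\qquad\psi(x,x)=0 .
\]
The function $\psi$ is symmetric and $W$-invariant.

A sum of this form can be attached to any subdivision of a geodesic. By \eqref{eq:ell}, deleting one subdivision point lowers it by at least $1$ and by at most $m+1+C_0$. Put $C_1=3(m+1+C_0)$. Lemma~\ref{lem:pivots} gives
\begin{equation}\label{eq:psi}
\psi(x,v)+\psi(v,y)-C_1\leq\psi(x,y)\leq\psi(x,v)+\psi(v,y)\qquad\text{for }v\in[x,y].
\end{equation}
Equality holds on the right exactly when $v$ is $x$, $y$ or a pivot of $(x,y)$. If $y$ and $y'$ are adjacent, then one of them lies on a geodesic from $x$ to the other. So $\psi$ is $C_1$-Lipschitz in each variable.

For an integer $N>18C_1$ we put
\[
\Theta(x,y)=N\,d(x,y)+\psi(x,y).
\]
If $v\notin[x,y]$, then applying \eqref{eq:psi} at the median of $x,v,y$ gives
\begin{equation}\label{eq:defect}
\Theta(x,y)\leq\Theta(x,v)+\Theta(v,y)-2N+2C_1 .
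\end{equation}
In particular, $\Theta$ is a $W$-invariant metric.

\begin{lemma}\label{lem:theta}
\textup{(i)} Let $x_0,\dots,x_r$ be vertices with $x_{i-1}\neq x_i$ for all $i$. Then $\Theta(x_0,x_r)=\sum\Theta(x_{i-1},x_i)$ if and only if $x_i$ is a pivot of $(x_{i-1},x_{i+1})$ for all $0<i<r$. In this case the pivots of $(x_0,x_r)$ are $x_1,\dots,x_{r-1}$ and the pivots of the pairs $(x_{i-1},x_i)$. The directions at $x_i$ are $S(x_i,x_{i-1})$ and $S(x_i,x_{i+1})$.

\noindent\textup{(ii)} Let $w$ be the shortest element of $W_iwW_j$, and suppose that $(o_i,wo_j)$ has no pivot. Then $\Theta(o_i,w'o_j)<\Theta(o_i,wo_j)$ for all $w'<w$.
\end{lemma}

\begin{proof}
(i) For $r=2$ this follows from \eqref{eq:psi}, \eqref{eq:defect} and Lemma~\ref{lem:pivots}. In general, equality for the whole chain forces equality for consecutive triples. The converse and the remaining claims follow by induction. Indeed, if $x_{r-2}$ is a pivot of $(x_0,x_{r-1})$, then $S(x_{r-1},x_0)=S(x_{r-1},x_{r-2})$.

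(ii) Consider the wall of a reflection of $W$. Let $f$ be the map folding the plane onto the side of the wall that contains the base chamber. It sends edges of $X$ to edges, and it does not increase $d$, $\ell$ or distances in links. We claim that
\begin{equation}\label{eq:fold}
\Theta(fx,fy)\leq\Theta(x,y),
\end{equation}
with strict inequality if $(x,y)$ has no pivot and $\ell(fx,fy)<\ell(x,y)$.

Suppose first that $d(fx,fy)<d(x,y)$. A geodesic from $x$ to $y$ then has a vertex $v$ on the wall, and $v\notin[fx,fy]$. By invariance, $\Theta(fx,v)=\Theta(x,v)$ and $\Theta(v,fy)=\Theta(v,y)$. So \eqref{eq:defect} and \eqref{eq:psi} give $\Theta(fx,fy)\leq\Theta(x,y)-2N+3C_1<\Theta(x,y)$.

Suppose now that $d(fx,fy)=d(x,y)$. Then $f$ sends geodesics from $x$ to $y$ to geodesics, and $\angle_{fv}(fx,fy)\leq\angle_v(x,y)$ at their interior vertices. Thus every pivot of $(fx,fy)$ is the image of a pivot of $(x,y)$. With the $v_i$ as above,
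\[
\psi(fx,fy)\leq\sum_i\big(\ell(fv_i,fv_{i+1})+m+1\big)\leq\psi(x,y).
\]
If $(x,y)$ has no pivot and $\ell(fx,fy)<\ell(x,y)$, the second inequality is strict. This proves the claim.

Finally, $w'$ is obtained from $w$ by a sequence of reflections which decrease length. Each step is given by a folding that fixes $o_i$. The first step strictly decreases $\ell(o_i,wo_j)=\ell(w)$, so (ii) follows from \eqref{eq:fold}.
\end{proof}

\subsection{A representation with prescribed leading terms}
A \emph{turn} is a $W^+$-orbit of triples $(v,S,S')$, where $S$ and $S'$ are simplices in the link of $v$ at distance at least $3$. There are finitely many turns. Let $\F$ be a finite field of characteristic $p$, and let $z$ be a function from the set of turns to $\F^\times$. Define
\[
z(x,y)=\prod_{v\text{ pivot of }(x,y)}z\big(v,S(v,x),S(v,y)\big),\qquad\omega(x,y)=z(x,y)\,t^{\psi(x,y)} .
\]
These functions are $W^+$-invariant.

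\begin{proposition}\label{prop:rep}
For every large enough $N$ there are a representation $\rho:W\to\GL_n(\F[t])$, linear forms $\lambda_+,\lambda_-$ on the space of $n\times n$ matrices over $K$, and a constant $C$, such that for all $w\in W$:
\begin{enumerate}
\item $\deg\rho(w)\leq\Theta(o,wo)+C$;
\item $\lambda_+(\rho(w))=z(o,wo)\,t^{\Theta(o,wo)}+(\text{terms of lower degree})$; and
\item $\lambda_-(\rho(w))=\sgn(w)\,\lambda_+(\rho(w))$.
\end{enumerate}
Moreover, $\rho$ is injective on $\F[W']$ for every finite subgroup $W'<W$.
\end{proposition}

We need two lemmas. For vertices $x$ and $v$, define a function on the vertices of $X$ by
\[
f_{x,v}(y)=\begin{cases}\omega(x,y)/\omega(x,v)&\text{if }v\in[x,y],\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:finite}
For fixed $v$, there are only finitely many functions $f_{x,v}$.
\end{lemma}

\begin{proof}
Let $x\neq v$. The cone $\mathcal{C}=\{y:v\in[x,y]\}$ is determined by $S(v,x)$, so we may fix it. Suppose that $(x,v)$ has at least two pivots, and let $x'$ be the second last. By Lemma~\ref{lem:pivots}, $\omega(x,y)/\omega(x',y)$ is constant on $\mathcal{C}$, and $S(v,x')=S(v,x)$. Thus $f_{x,v}=f_{x',v}$. We may therefore assume that $(x,v)$ has at most one pivot $u$. If it has none, put $u=x$. For $y\in\mathcal{C}$, all pivots of $(x,y)$ lie in $\{u\}\cup[v,y]$.

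Let $x'$ be $x$, $u$ or a neighbour of $u$. Consider the functions
\begin{equation}\label{eq:cone}
y'\mapsto d(x',y')-d(x',v),\qquad y'\mapsto\ell(x',y')-\ell(x',v)
\end{equation}
on the $1$-neighbourhood of $\mathcal{C}$. By hyperbolicity, every geodesic from $x'$ to such a $y'$, in $X$ or in the Cayley graph of $W$, passes within uniformly bounded distance of $v$. So the first function is determined by the values of $d(x',\cdot)-d(x',v)$ on a fixed finite set of vertices. The second is determined by the distances from the coset $x'$ to a fixed finite set of elements of $W$, normalised by subtracting $\ell(x',v)$. All these numbers are bounded integers, so only finitely many functions \eqref{eq:cone} occur.

Index the edges at $u$ by moving $u$ to $o_1$ or $o_2$ with an element of $W^+$. Record the functions \eqref{eq:cone}, the type of $u$, whether $u=x$, the sets $S(u,v)$ and (if $u\neq x$) $S(u,x)$, and the bounded integer $\ell(x,u)+\ell(u,v)-\ell(x,v)$. There are finitely many possible records. For $y\in\mathcal{C}$, the record determines $S(u,y)$, and also $S(u',x)$ for all $u'\in[v,y]$. Hence it determines the pivots of $(x,y)$ and their turns. It then determines $z(x,y)/z(x,v)$ and $\psi(x,y)-\psi(x,v)$.
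\end{proof}

Say that two half-spaces of $X$ are \emph{in contact} if their hyperplanes are dual to edges with a common vertex. The two hyperplanes are allowed to coincide. By residual finiteness there is a torsion-free finite index normal subgroup $\Sigma\unlhd W$, contained in $W^+$, whose non-trivial elements move every vertex a distance greater than $6$.

\begin{lemma}\label{lem:contact}
There is a finite index subgroup $\Sigma'<\Sigma$, normal in $W$, with the following property. If $(H_1,H_2)$ and $(H_1',H_2')$ are pairs in contact with $H_1'\in\Sigma'H_1$ and $H_2'\in\Sigma'H_2$, then the two pairs lie in the same $\Sigma$-orbit.
\end{lemma}

\begin{proof}
There are finitely many $\Sigma$-orbits of pairs in contact. Let $(H_1,H_2)$ represent one of them, and let $\Sigma_1,\Sigma_2<\Sigma$ be the cyclic stabilisers of $H_1,H_2$. The set of $g\in\Sigma$ for which $H_1$ and $gH_2$ are in contact is a finite union of double cosets $\Sigma_1g\Sigma_2$. Double cosets of finitely generated subgroups of a surface group are closed in the profinite topology \cite{Nib92}. Hence we can choose $\Sigma'$ disjoint from all of these double cosets other than $\Sigma_1\Sigma_2$, for all the representatives at once.
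\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rep}]
\emph{Step 1: operators along edges.} Let $E_v$ be the $\F[t^{\pm1}]$-module spanned by the functions $f_{x,v}$. It is free of finite rank by Lemma~\ref{lem:finite}, and $W^+$ permutes the modules $E_v$. We measure degrees in $E_v\otimes K$ with respect to the $\F[[1/t]]$-lattice spanned by the $f_{x,v}$. This differs by a bounded amount from the degree with respect to any basis.

For an oriented edge $e$ from $v$ to $v'$, let $H_e$ be the dual half-space containing $v'$. Let $\Phi_e$ be multiplication by the indicator function of $H_e$. Then
\[
\Phi_ef_{x,v}=\begin{cases}\dfrac{\omega(x,v')}{\omega(x,v)}\,f_{x,v'}&\text{if }x\notin H_e,\\[1ex]0&\text{if }x\in H_e,\end{cases}
\]
so $\Phi_e$ maps $E_v$ to $E_{v'}$. For an edge path $\gamma$ from $v$ to $v'$, let $\Phi_\gamma$ be the composition of the operators $\Phi_e$ along $\gamma$. If $\Phi_\gamma f_{x,v}\neq0$, then $v\in[x,v']$. Hence \eqref{eq:psi} gives
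\begin{equation}\label{eq:path}
\deg\Phi_\gamma\leq\psi(v,v').
\end{equation}

\emph{Step 2: a flat connection.} Let $E=\bigoplus E_v$, with one summand for each vertex of $X/\Sigma'$. The \emph{label} of an oriented edge $e$ is the orbit $\Sigma'H_e$. For a label $\alpha$, write $\bar\alpha$ for the orbit of the complementary half-spaces. Lemma~\ref{lem:contact}, applied to the pairs $(H,H)$ and $(H,H')$, shows that half-spaces in contact with the same label are equal. Let $\Phi_\alpha\in\End(E)$ be the sum of the $\Phi_e$ over the oriented edges of $X/\Sigma'$ with label $\alpha$. Put
\[
\Psi_\alpha=\Phi_\alpha-\Phi_{\bar\alpha},\qquad T_\alpha=1+t^N\Psi_\alpha .
\]
No two consecutive edges of a path have the same label. Consecutive edges with labels $\alpha$ and $\bar\alpha$ have complementary half-spaces. Hence $\Psi_\alpha^2=0$ and $T_{\bar\alpha}=T_\alpha^{-1}$.

Suppose that $\alpha$ and $\beta$ label two half-spaces whose hyperplanes cross. By Lemma~\ref{lem:contact}, any two consecutive edges with labels $\alpha,\beta$ are dual to crossing hyperplanes, and so run along two sides of a square. The other two sides form a path with labels $\beta,\alpha$, with the same endpoints and the same half-spaces. Thus $\Phi_\alpha\Phi_\beta=\Phi_\beta\Phi_\alpha$. The same holds with $\bar\alpha$ or $\bar\beta$, so $T_\alpha$ and $T_\beta$ commute.

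Since $X$ is simply connected, the product
\[
T(x,y)=T_{\alpha_r}\cdots T_{\alpha_1}
\]
along a path from $x$ to $y$ with labels $\alpha_1,\dots,\alpha_r$ depends only on $x$ and $y$. It is $\Sigma'$-invariant. We fix a basis of $E$ and take $N$ so large that all $T_\alpha$ have entries in $\F[t]$.

\emph{Step 3: degrees.} Let $y_0,\dots,y_r$ be a geodesic with labels $\alpha_1,\dots,\alpha_r$. We claim that
\begin{equation}\label{eq:run}
\deg(\Psi_{\alpha_r}\cdots\Psi_{\alpha_1})\leq\psi(y_0,y_r)+8C_1 .
\end{equation}
This product is a signed sum of operators $\Phi_\gamma$, where $\gamma=(y_0',\dots,y_r')$ is a path whose $i$-th label is $\alpha_i$ or $\bar\alpha_i$. For $r=1$ the claim follows from \eqref{eq:path}.

Let $r\geq2$ and $0<i<r$. By Lemma~\ref{lem:contact}, some $g_i\in\Sigma$ carries the two hyperplanes crossed by the geodesic just before and after $y_i$ to the corresponding hyperplanes of $\gamma$. The carriers of two distinct hyperplanes of $X$ meet in at most a vertex, an edge or a square, since their intersection is convex and $m\geq5$. Therefore $d(y_i',g_iy_i)\leq2$. It follows that $d(g_iy_i,g_{i+1}y_i)\leq6$ for $0<i<r-1$, so all the $g_i$ equal a single element $g$. The endpoints of $\gamma$ lie within distance $4$ of $gy_0$ and $gy_r$. Now \eqref{eq:run} follows from \eqref{eq:path} and the Lipschitz property of $\psi$.

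Expand $T(y_0,y_r)=\prod(1+t^N\Psi_{\alpha_i})$, and consider a term in which the summand $1$ is chosen $l$ times. It is a product of at most $l+1$ runs as in \eqref{eq:run}. These are obtained by cutting the geodesic at no more than $2l$ points. By \eqref{eq:psi}, the term has degree at most
\begin{equation}\label{eq:error}
\Theta(y_0,y_r)-lN+2lC_1+8(l+1)C_1 .
\end{equation}
For $l\geq1$ this is less than $\Theta(y_0,y_r)$, because $N>18C_1$. In particular $\deg T(x,y)\leq\Theta(x,y)+8C_1$.

Let $\mathrm{ev}_y$ be the linear form on $E$ which evaluates the $E_y$-component at $y$. It depends only on $\Sigma'y$, and it does not increase degrees because $f_{x,y}(y)=1$. Put
\[
F(y)=\mathrm{ev}_y\big(T(o,y)f_{o,o}\big).
\]
Take $y_0=o$ and $y_r=y$ above. The only edge leaving $y_{i-1}$ with label $\alpha_i$ or $\bar\alpha_i$ is the $i$-th edge of the geodesic. So the term with $l=0$ sends $f_{o,o}$ to $t^{Nr}\omega(o,y)f_{o,y}$. Together with \eqref{eq:error}, this gives
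\[
F(y)=z(o,y)\,t^{\Theta(o,y)}+(\text{terms of lower degree}).
\]

\emph{Step 4: induction to $W$.} For $g\in\Sigma'$ let $\sigma(g)$ be the transpose of $T(o,go)$. This is a representation of $\Sigma'$ over $\F[t]$. Let $\rho$ be the induced representation of $W$. If $\mathcal{R}\ni1$ is a transversal for $\Sigma'$, then the blocks of $\rho(w)$ are the matrices $\sigma(\tau w\tau'^{-1})$ for $\tau,\tau'\in\mathcal{R}$, read as zero when $\tau w\tau'^{-1}\notin\Sigma'$. This gives (1).

For $w=g\tau'$ with $g\in\Sigma'$ we have
\[
F(wo)=\mathrm{ev}_{\tau'o}\big(T(o,\tau'o)\,T(o,go)f_{o,o}\big),\qquad\sgn w=\sgn\tau' .
\]
So $F(wo)$ and $\sgn(w)F(wo)$ are linear functions of the first row of blocks of $\rho(w)$. This gives (2) and (3). Finally, $\Sigma'$ is normal and torsion-free, so $\rho$ restricts to a multiple of the regular representation on every finite subgroup.
\end{proof}

\section{Quasi-isometrically embedded Kazhdan groups}\label{sec:proofs}

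We now put the elements of $\Lambda$ in a form adapted to $\Theta$, choose the function $z$, and prove the main results.

\subsection{Normal factorisations}
A \emph{factorisation} of $g\in\Lambda$ is an expression
\[
g=h_0\,\pi_1\,h_1\cdots\pi_r\,h_r,\qquad r\geq0,
\]
together with indices $j_0,\dots,j_r\in\{1,2\}$, where $j_0=j_r=1$. Here $h_i\in P_{j_i}$, and each $\pi_i$ is a possibly empty product of letters. Let $w_i\in W$ be the product of the types of the letters of $\pi_i$. Put $\Pi_i=(o_{j_{i-1}},w_io_{j_i})$, and for $0<i<r$ let
\[
D_i=\big\{u\in W_{j_i}:\ o_{j_i}\text{ is a pivot of }(w_i^{-1}o_{j_{i-1}},\,uw_{i+1}o_{j_{i+1}})\big\}.
\]
The factorisation is \emph{normal} if the following hold for all $i$ for which they make sense:
\begin{enumerate}
\item[(N1)] the types of $\pi_i$ form a reduced word, $w_i$ is the shortest element of $W_{j_{i-1}}w_iW_{j_i}$, and the two vertices of $\Pi_i$ are distinct;
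\item[(N2)] $\supp h_i$ meets $D_i$; and
\item[(N3)] $\Pi_i$ has no pivot.
\end{enumerate}

\begin{lemma}\label{lem:long}
If {\rm (N1)} holds, then $D_i$ contains every $u\in W_{j_i}$ with $\ell(u)\geq10$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:square}(ii), the two directions at $o_{j_i}$ contain $e_0$ and $ue_0$ respectively. If these edges are at distance $l$ in the link, then $\ell(u)\leq2l+1$. Thus $l\geq5$, and the directions are at distance at least $3$.
\end{proof}

\begin{proposition}\label{prop:normal}
Every $g\in\Lambda$ has a normal factorisation.
\end{proposition}

\begin{proof}
Define the cost of a factorisation to be $19r$ plus twice the total number of letters in the $\pi_i$. Choose a factorisation of minimal cost.

Letters of types $a$ and $b$ commute in $\Lambda$. After any sequence of such commutations, $\pi_i$ has the following properties.
\begin{itemize}
\item No two adjacent letters have the same type. Otherwise their product is a single letter or a central element of $Z$.
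\item The first letter is not in a subgroup $U_s$ with $s\in W_{j_{i-1}}$, and the last is not in one with $s\in W_{j_i}$. Otherwise it could be absorbed into $h_{i-1}$ or $h_i$.
\item No ten consecutive letters have types alternating between $c$ and $a$, or between $c$ and $b$. Otherwise they could be made into a new factor in $P_1$ or $P_2$, lowering the cost by $1$.
\end{itemize}
So no braid move of length $m$ ever applies to the word of types. By Tits' theorem this word is reduced, and
\begin{equation}\label{eq:comm}
\text{all reduced words for $w_i$ are related by commutations $ab\leftrightarrow ba$.}
\end{equation}
The second property then shows that $w_i$ is the shortest element of its double coset. If the vertices of $\Pi_i$ coincided, then $\pi_i$ would be empty and $j_{i-1}=j_i$, and we could merge $h_{i-1}$ with $h_i$. Thus (N1) holds.

For $0<i<r$, the factor $h_i$ is not an element of $Z$ times at most nine letters. Otherwise, merging $\pi_ih_i\pi_{i+1}$ would lower the cost. By Lemma~\ref{lem:letters}(ii), $\supp h_i$ contains an element of length at least $10$. So (N2) holds by Lemma~\ref{lem:long}.

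It remains to remove pivots while keeping (N1), (N2) and \eqref{eq:comm}. Let $v\in Wo_j$ be a pivot of $\Pi_i$. The geodesic in Lemma~\ref{lem:square}(ii) passes through $v$. Hence $w_i=w'uw''$ with lengths adding, where $v=w'o_j$ and $u\in W_j$. Enlarging $u$, we may assume that $w'$ is shortest in $w'W_j$ and that $w''$ is shortest in $W_jw''$. By \eqref{eq:comm} we can commute letters and write $\pi_i=\pi'h\pi''$, where the types of the three factors form reduced words for $w'$, $u$ and $w''$. We take $h\in P_j$ as a new factor.

The elements $w'$ and $w''$ satisfy (N1) and \eqref{eq:comm}. The new factor satisfies (N2), since $h(u)\neq0$ and $v$ is a pivot. All geodesics joining the vertices of $\Pi_i$ pass through $v$, so the sets $D_l$ of the old factors are unchanged. By Lemma~\ref{lem:pivots} the total number of pivots has dropped by one. Repeating this gives (N3).
\end{proof}

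\subsection{The choice of $z$}
Let $S,S'$ be simplices in the link of $o_j$, and let $D$ be the set of $u\in W_j$ such that $S$ and $uS'$ are at distance at least $3$. For $u\in D$ and $\epsilon=\pm1$ put
\[
z_\epsilon(u)=z(wo_j,\,wS,\,wuS'),\qquad\text{where }\sgn w=\epsilon .
\]
This does not depend on the choice of $w$. For $h\in P_j$ define a $2\times2$ matrix $M(h,S,S')$, with rows and columns indexed by $\pm1$, by
\[
M(h,S,S')_{\epsilon,\epsilon'}=\sum_{u\in D,\ \sgn u=\epsilon\epsilon'}h(u)\,z_\epsilon(u).
\]

\begin{lemma}\label{lem:z}
There are a finite field $\F\supset\F_{q^2}$ and a function $z$ with values in $\F^\times$ such that $M(h,S,S')$ is invertible whenever $\supp h$ meets $D$.
\end{lemma}

\begin{proof}
The determinant is a polynomial over $\F_{q^2}$ in the values of $z$, and there are finitely many choices of $j,h,S,S'$. It is therefore enough to find, for each choice, a function $z$ with values in $\{0,\pm1\}$ for which the determinant is non-zero.

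Let $s,s'\in W_j$ be the reflections stabilising $S$ and $S'$, and let $u_0\in D\cap\supp h$. By \eqref{eq:real}, one of $h(u_0)$ and $h(u_0s')$ lies in $\F_q$ and the other in $\iota\F_q$. So their sum is not zero. Hence there are $\eta=\pm1$ and a function $\chi:D\to\{0,\pm1\}$, supported on $\langle s\rangle u_0\langle s'\rangle$, with
\[
\chi(su)=\eta\chi(u),\qquad\chi(us')=\chi(u),\qquad\kappa:=\sum_u\chi(u)h(u)\neq0 .
\]
Indeed, if $su_0\in u_0\langle s'\rangle$ we take $\eta=1$. Otherwise one of the two signs works, because $p$ is odd.

The pairs $(\epsilon,u)$ and $(\epsilon',u')$ define the same turn exactly when either $\epsilon'=\epsilon$ and $u'\in u\langle s'\rangle$, or $\epsilon'=-\epsilon$ and $u'\in su\langle s'\rangle$. Thus there is a function $z$ with $z_1=\chi$ and $z_{-1}=\eta\chi$. Write $\kappa=\kappa_++\kappa_-$ according to the sign of $u$. Then $\kappa_+\in\F_q$ and $\kappa_-\in\iota\F_q$, and
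\[
\det M(h,S,S')=\det\begin{pmatrix}\kappa_+&\kappa_-\\\eta\kappa_-&\eta\kappa_+\end{pmatrix}=\eta\,\kappa\bar\kappa\neq0 .\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}
Fix $\F$ and $z$ as in Lemma~\ref{lem:z}. They do not depend on $N$. Then fix $N$ and $\rho$ as in Proposition~\ref{prop:rep}. We also write $\rho$ for the induced representation of $\Lambda$. The \emph{weight} of a normal factorisation is $\theta=\sum_{i=1}^r\Theta(\Pi_i)$.

\begin{proposition}\label{prop:degree}
There is $C>0$ such that $|\deg\rho(g)-\theta|\leq C$ whenever $g\in\Lambda$ has a normal factorisation of weight $\theta$.
\end{proposition}

\begin{proof}
Expand the product $h_0\pi_1h_1\cdots\pi_rh_r$ in $\F_{q^2}[W]$. By Lemma~\ref{lem:letters}(i), each term is a multiple of an element
\[
w=u_0w_1'u_1\cdots w_r'u_r,\qquad u_i\in W_{j_i},\quad w_i'\leq w_i .
\]
Put $x_i=u_0w_1'u_1\cdots w_i'o_{j_i}$, so that $x_0=o$ and $x_r=wo$. By Lemma~\ref{lem:theta}(ii), $\Theta(x_{i-1},x_i)\leq\Theta(\Pi_i)$, with equality only if $w_i'=w_i$. Therefore $\Theta(o,wo)\leq\theta$. Proposition~\ref{prop:rep}(1) now gives the upper bound on $\deg\rho(g)$.

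By Lemma~\ref{lem:theta}(i), we have $\Theta(o,wo)=\theta$ exactly when $w_i'=w_i$ for all $i$ and $u_i\in D_i$ for $0<i<r$. In that case the pivots of $(o,wo)$ are $x_1,\dots,x_{r-1}$, by (N3), and
\[
z(o,wo)=\prod_{0<i<r}z_{\epsilon_i}(u_i),\qquad\epsilon_i=\sgn(u_0w_1u_1\cdots w_i).
\]
Here the $i$-th factor is taken with respect to
\[
S_i=S(o_{j_i},w_i^{-1}o_{j_{i-1}}),\qquad S_i'=S(o_{j_i},w_{i+1}o_{j_{i+1}}).
\]

For $0<i<r$ let $M_i=M(h_i,S_i,S_i')$. This matrix is invertible by (N2) and Lemma~\ref{lem:z}. For $i\in\{0,r\}$ define $M_i$ by the same formula, with $D=W_1$ and with $1$ in place of $z_\epsilon(u)$. Its determinant is the product of the images of $h_i$ under the trivial and the sign representation. This is non-zero because $h_i$ is a unit. Let $J_i$ be the permutation matrix of $\epsilon\mapsto\epsilon\sgn w_i$. Then the row vector
\[
(\xi_1,\xi_{-1})=\Big(\prod_{i=1}^r\pi_i(w_i)\Big)\,(1,0)\,M_0J_1M_1\cdots J_rM_r
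\]
is non-zero.

The entry $\xi_\epsilon$ is the sum, over the terms with $\Theta(o,wo)=\theta$ and $\sgn w=\epsilon$, of the coefficient of the term times $z(o,wo)$. By Proposition~\ref{prop:rep}, the coefficient of $t^\theta$ in $\lambda_\pm(\rho(g))$ is $\xi_1\pm\xi_{-1}$. At least one of these two is non-zero. As $\lambda_\pm$ are fixed linear forms, this gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:units}(2)]
Let $g$ have a normal factorisation of weight $\theta$. By (N1) we have $\Theta(\Pi_i)\geq\ell(w_i)+1$. So the word length of $g$ with respect to $P_1\cup P_2$ satisfies
\begin{equation}\label{eq:length}
|g|\leq r+1+\sum_i\ell(w_i)\leq\theta+1 .
\end{equation}
By Propositions~\ref{prop:normal} and~\ref{prop:degree}, $\rho$ is a quasi-isometric embedding. Its kernel is a finite normal subgroup. It therefore fixes a point of the ${\rm CAT}(-1)$ complex and lies in one of $P_0,P_1,P_2$. By the last assertion of Proposition~\ref{prop:rep}, $\rho$ is injective on these groups. So $\rho$ is faithful.
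\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $q>3$ so large that $\varepsilon(U_a,U_c)<\frac12$. By Theorem~\ref{thm:units}, $\Lambda$ is hyperbolic and linear, and hence residually finite. It has finitely many conjugacy classes of finite subgroups, and $\det\rho$ takes values in the finite group $\F[t]^\times$. So there is a torsion-free finite index subgroup $\Gamma<\Lambda$ with $\rho(\Gamma)<\SL_n(\F[t])$.

The group $\Gamma$ acts freely and cocompactly on the ${\rm CAT}(-1)$ complex and has property (T), which proves (1). Restriction of scalars from $\F[t]$ to $\F_p[t]$ preserves degrees of matrices, which proves (2). By Theorem~\ref{thm:triangle}(2), every representation $\Gamma\to\GL_d(\mathbb{C})$ fixes a point of the Hadamard manifold $\GL_d(\mathbb{C})/\mathsf{U}(d)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Keep $q$, $\Lambda$ and $\Gamma$ as in the previous proof. Let $k$ be a finite extension of $K$ over which the composition factors $\rho_1,\dots,\rho_l$ of the representation $\rho$ of $\Lambda$ are absolutely irreducible. We first show that one of them is a quasi-isometric embedding.

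Let $h_*\in P_1$ be a product of ten letters of alternating types $a$ and $c$. For each $g\in\Lambda\smallsetminus P_1$ choose a normal factorisation, and let $\theta(g)$ be its weight. Let $g^\circ\in P_1gP_1$ be obtained by replacing $h_0$ by $1$ and $h_r$ by $h_*$. By Lemma~\ref{lem:long}, concatenating these factorisations gives a normal factorisation of any product $g_1^\circ\cdots g_l^\circ$, and of all its powers. Proposition~\ref{prop:degree} applied to the powers shows that $\rho(g_1^\circ\cdots g_l^\circ)$ has an eigenvalue of degree at least $\sum\theta(g_i)$. It also gives $C'>0$ with $\deg\rho_j(g^\circ)\leq\theta(g)+C'$ for all $j$ and $g$.

Suppose that for each $j$ there is $g_j$ with $\deg\rho_j(g_j^\circ)<\theta(g_j)-lC'$. Then
\[
\deg\rho_j(g_1^\circ\cdots g_l^\circ)<\sum_i\theta(g_i)\qquad\text{for every }j,
\]
which contradicts the bound on the eigenvalue. So for some $j$, say $j=1$, we have $\deg\rho_1(g^\circ)\geq\theta(g)-lC'$ for all $g$. By \eqref{eq:length}, $\rho_1$ is a quasi-isometric embedding. In particular it has finite kernel and is faithful on $\Gamma$.

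Let $V$ be the space of $\rho_1$ over $\bar k$, and let $\mathbf{H}$ be the identity component of the Zariski closure of $\rho_1(\Lambda)$. This is a $k$-group, and it is reductive because $V$ is irreducible. It is not a torus, since $\Lambda$ is infinite and has property (T). We show that it is almost simple.

Let $u_s$ be the image under $\rho_1$ of a generator of $U_s$. It has order prime to $p$ and at most two eigenvalues. If there are two, their ratio $\zeta$ has order $q+1>4$. The eigenvalues of conjugation by $u_s$ on $\End(V)$ lie in $\{1,\zeta,\zeta^{-1}\}$. Neither spectrum contains a coset of a non-trivial group of roots of unity. Consequently, $u_s$ cannot permute non-trivially a family of independent non-zero subspaces of $V$ or of $\End(V)/\bar k$.

Applying this to the isotypic components of $\mathbf{H}$ shows that $V$ is isotypic for $\mathbf{H}$. So the simple factors of $\mathbf{H}$ span commuting matrix subalgebras of $\End(V)$, and these are independent modulo scalars. Each of them is therefore normalised by all the $u_s$. Choose one, and write it as $\End(V_1)\otimes1$, where $V=V_1\otimes V_2$ and $\dim V_1>1$. By the Skolem--Noether theorem, each $u_s$ is a tensor product of two operators. One of these two is scalar, because $u_s$ has at most two eigenvalues and $\zeta\neq-1$.

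Suppose that $\dim V_2>1$. By irreducibility, some $u_s$ acts non-trivially on $\mathbb{P}(V_1)$ and some $u_s$ acts non-trivially on $\mathbb{P}(V_2)$. Then one of $u_a,u_b,u_c$ commutes with the other two. Any two of them generate a finite group, so $\rho_1(\Lambda)$ is finite, a contradiction. Hence one simple factor of $\mathbf{H}$ acts irreducibly on $V$. As $\det\rho_1$ has finite image, $\mathbf{H}$ equals this factor.

Put $\Gamma_0=\rho_1(\Gamma)\cap\mathbf{H}(k)$. This group has finite index in $\rho_1(\Lambda)$, so it satisfies (1) and (2). Being discrete and torsion-free, it acts freely on the quotient of $\mathbf{H}(k)$ by any compact open subgroup. If it had finite covolume, it would therefore be cocompact, and thus quasi-isometric to the Bruhat--Tits building of $\mathbf{H}(k)$. By hyperbolicity this building would be a tree. Then $\Gamma_0$ would be free, contradicting property (T). This proves (3).
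\end{proof}

We conclude with two remarks.

\begin{rmk}
The group $\Gamma$ is residually finite and has cohomological dimension two. Hyperbolic groups need not be residually finite \cite{OAI26}, and by property (T) the residual finiteness of $\Gamma$ cannot come from a cubulation as in \cite{Ago13}. By Theorem~\ref{thm:main}(3), $\Gamma$ has no Anosov representation into a real linear Lie group. Applying (3) to all Galois conjugates shows that every representation of $\Gamma$ over a ring of algebraic integers has finite image.
\end{rmk}

\begin{rmk}
Our argument uses in an essential way that the coefficient field is finite and of odd characteristic, and it gives no useful bound on $n$. It does not cover local fields of characteristic $2$ or $0$. In particular, we do not know whether the groups in Theorem~\ref{thm:main} have unbounded representations over finite extensions of $\mathbb{Q}_p$.
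\end{rmk}

\end{document}
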